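\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,amscd,hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{con}[teo]{Condition}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\End}{{\rm End}}
\newcommand{\Nm}{{\rm Nm}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\ad}{{\rm ad}}
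\newcommand{\der}{{\rm der}}

\title{Categoricity of Siegel modular varieties and the Mumford--Tate conjecture for abelian fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $\mathcal L_{\omega_1,\omega}$-sentence describing the uniformisation of $\cA_g$ is categorical in every infinite cardinality for $g\le7$. This was known for $g\le 3$. The obstacle at $g=4$ is the Mumford--Tate conjecture for abelian fourfolds with endomorphism ring $\ZZ$, which we prove. For an arbitrary Shimura variety we obtain categoricity over the algebraic points.
\end{abstract}

\section{Introduction}

Let $(G,X)$ be a Shimura datum with reflex field $E$, let $X^+$ be a component of $X$, and let $\Gamma\subset G^\ad(\QQ)^+$ be the image of a congruence subgroup of $G(\QQ)_+$. The quotient $\Gamma\backslash X^+$ has a canonical model $S$ over $E^{\rm ab}$, which we call a \emph{Shimura variety}. Write $p:X^+\to S(\CC)$ for the uniformisation, and $F_0\subset\Qb$ for the field generated over $E^{\rm ab}$ by the coordinates of the special points. The main example is the moduli space $\cA_g$ of principally polarised abelian varieties of dimension $g$.

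A map of sets $q:X^+\to S(\CC)$ satisfies the \emph{standard fibres} condition if its fibres are the $\Gamma$-orbits. It satisfies the \emph{special subvarieties} condition if $q(Y)=p(Y)$ for every special domain $Y\subset(X^+)^n$ (see Section \ref{domains}). Daw and Harris \cite{DH} showed that such conditions determine $p$ when $S$ is a modular curve or a Shimura curve over $\QQ$. For those curves, the second condition amounts to their special points and modularity conditions. Their theorem is contained in the following one.

\begin{teo}\label{main}
Let $S$ be $\cA_g$ with $g\le7$ or, more generally, a Shimura variety with the same adjoint group and domain as a subdatum of the Siegel datum of genus $g\le7$. If $q:X^+\to S(\CC)$ satisfies the standard fibres and special subvarieties conditions, then there is a commutative diagram
\[
\begin{CD}
X^+ @>\varphi>> X^+\\
@VVpV @VVqV\\
S(\CC) @>\sigma>> S(\CC)
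\end{CD}
\]
in which $\sigma$ is an automorphism of $\CC$ over $F_0$ and $\varphi$ is a $G^\ad(\QQ)^+$-equivariant bijection preserving every special domain.
\end{teo}

The same conditions make sense over any algebraically closed field containing $F_0$. They define a class of two-sorted structures, which we call \emph{covers} (Section \ref{axioms}). The \emph{algebraic part} of a cover is the substructure lying over $S(\Qb)$.

\begin{teo}\label{model}
Let $S$ be any Shimura variety. Consider two covers of $S$ whose fields have the same transcendence degree.
\begin{enumerate}
\item[(1)] Every isomorphism between their algebraic parts extends to an isomorphism of covers.
\item[(2)] Suppose that $S$ has the same adjoint group and domain as a subdatum of a Siegel datum, so that each $x\in X^+$ gives an abelian variety $A_x$. If the Mumford--Tate conjecture holds for $A_x$ whenever $p(x)\in S(\Qb)$, then the two covers are isomorphic.
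\end{enumerate}
\end{teo}

Most of our effort goes into the hypothesis of (2). For an abelian variety $A$ over a number field $K\subset\CC$, let $G_\ell$ be the identity component of the Zariski closure of the Galois image on the Tate module $T_\ell$. Deligne \cite{De} proved that $G_\ell$ lies in the Mumford--Tate group, and the conjecture asserts equality.

\begin{teo}\label{MT}
The Mumford--Tate conjecture holds for all abelian varieties of dimension at most $7$ over number fields.
\end{teo}

The essential case is that of a fourfold with endomorphism ring $\ZZ$. By Moonen and Zarhin \cite{MZ}, each of the two groups is then either $\GSp_8$ or of the type $\SL_2^3$ discovered by Mumford. What remained open was to exclude that the Mumford--Tate group is $\GSp_8$ while $G_\ell$ is of Mumford's type. In that situation the Galois action singles out a family of isogenies that resembles a Hecke orbit on a curve. Modulo a prime of norm $Q$, the members fixed by Frobenius fall into at most $Q^{1/2+o(1)}$ isomorphism classes. The resulting congruences force a polynomial that vanishes on a few members to vanish on many more. A zero estimate shows that this cannot happen in a Hodge-generic isogeny class.

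The categoricity problem belongs to Zilber's programme on covers; see \cite{BZ,BHP}, and \cite{BN} for recent work on non-arithmetic curves. The closest earlier result is due to Eterovi\'c \cite{E}. He introduced the language used here, showed that categoricity is equivalent to two open image conditions, and verified them for $\cA_2$ and $\cA_3$. Our proof of Theorem \ref{model} is direct, but it follows the method of independent systems from \cite{BZ,BHP,E}.

For Theorem \ref{MT} we use Serre's Frobenius tori, which Noot \cite{No} applied to fourfolds of Mumford's type. Feeding congruences at many primes into a transcendence argument goes back to the proofs of the isogeny theorem by the Chudnovskys and Bost (see \cite{Bo}). That a set meeting few residue classes lies on a hypersurface of small degree is the principle of Walsh \cite{Wa}. We also use dependent random choice \cite{FS}. The zero estimate adapts the Hecke and B\'ezout technique of Edixhoven, Klingler and Yafaev (see \cite{KY}).

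One expects Theorem \ref{main} for every Shimura variety, and we do not prove this. By \cite{E}, it leads to further open cases of the Mumford--Tate conjecture. Our argument in Section \ref{four} depends on the exponent $1/2$ above, which is special to groups of Shimura curve type.

\section{Shimura varieties}

\subsection{Special domains}\label{domains}

Let $y\in(X^+)^n$ have Mumford--Tate group $M\subset(G^\ad)^n$. The set $Y=M(\RR)^+y$ is a \emph{special domain}, and $y$ is \emph{generic} in $Y$. Put $H_Y=M^\ad$, and let $\tilde H_Y$ be its simply connected cover. We call $Y$ \emph{simple} if $H_Y$ is non-trivial and $\QQ$-simple. A map between special domains is \emph{special} if its graph is a special domain. The following facts are standard (see \cite{Mo}).
\begin{enumerate}
\item[(S1)] Special domains form a countable family. It is closed under products, coordinate projections, rational translations and non-empty intersections (these are convex, hence connected). Two special maps that agree at a generic point are equal. A special map $Y\to X^+$ is equivariant for a homomorphism $\tilde H_Y\to G^\der$.
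\item[(S2)] The set $p(Y)$ is a closed irreducible subvariety of $S^n$, called a \emph{special subvariety}. Special points are dense in $Y$, so $p(Y)$ is defined over $F_0$.
\item[(S3)] Every special domain is specially isomorphic to a product of simple ones. The empty product is a special point.
\item[(S4)] (Goursat's lemma.) Let $Y_1,\dots,Y_r$ be simple. If a proper special subdomain of $\prod Y_i$ surjects onto every factor, then its image in some $Y_i\times Y_j$, $i\ne j$, is the graph of a special isomorphism.
\end{enumerate}

Let $F\supset F_0$ be algebraically closed. A point of $p(Y)(F)$ is \emph{generic} if it lies on no special subvariety of smaller dimension. For simple $Y$ and $Y'$, generic points $z\in p(Y)(F)$ and $z'\in p(Y')(F)$ are \emph{equivalent} if $(z,z')$ lies on the image of the graph of a special isomorphism $Y\to Y'$. Each of $z,z'$ is then algebraic over the other.

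\subsection{Galois representations}

A \emph{level} on $Y$ is a finite set $\Phi$ of special maps $Y\to X^+$ containing the coordinate maps. Put $p_\Phi=(p\circ f)_{f\in\Phi}$ and $Z_\Phi=p_\Phi(Y)$. Let $\Gamma_\Phi$ be the group of special automorphisms $\delta$ of $Y$ with $p_\Phi\circ\delta=p_\Phi$. For the smallest level we denote this group by $\Gamma_Y$; it is the arithmetic group induced by the stabiliser of $Y$ in $\Gamma^n$. By (S1), $\Gamma_\Phi$ contains the image of a congruence subgroup of $\tilde H_Y(\QQ)$. Hence it has finite index in $\Gamma_Y$, and the special subvariety $Z_\Phi$ is finite over $p(Y)$.

\begin{lem}\label{levels}
\begin{enumerate}
\item[(1)] If $y$ is generic in $Y$, $y'\in Y$ and $p_\Phi(y')=p_\Phi(y)$, then $y'=\delta y$ for a unique $\delta\in\Gamma_\Phi$.
\item[(2)] Let $f:\prod Y_i\to X^+$ be special. There are levels $\Phi_i$ on $Y_i$ such that, for generic $y_i\in Y_i$, the points $p_{\Phi_i}(y_i)$ determine $p(f(y_1,\dots,y_r))$.
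\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\iota=(f)_{f\in\Phi}$. Then $\iota(y')=\gamma\iota(y)$ with $\gamma\in\Gamma^\Phi$. This point is generic in $\gamma\iota(Y)$, so $\gamma\iota(Y)\subset\iota(Y)$, with equality by dimension. Take $\delta=\iota^{-1}\gamma\iota$.

(2) Let $\Delta_i\subset\Gamma_{Y_i}$ be the subgroup whose action on the $i$th variable preserves $p\circ f$. It has finite index. Fixing the other variables at special points gives special maps $f_s:Y_i\to X^+$. By density of special points, $\Delta_i$ is the common stabiliser of the $p\circ f_s$ in $\Gamma_{Y_i}$. As the index is finite, finitely many $f_s$ suffice. Thus $\Delta_i=\Gamma_{\Phi_i}$ for some level, and (1) applies.
\end{proof}

Put $\hat Z_Y=\varprojlim Z_\Phi$, and let $\overline\Gamma_Y$ be the completion of $\Gamma_Y$ with respect to the $\Gamma_\Phi$. The group $\Gamma_Y$ acts on $\hat Z_Y$ by permuting coordinates. By Lemma \ref{levels}, the fibre over a generic point is a torsor under $\overline\Gamma_Y$. Such statements pass from $\CC$ to any $F$, because each instance involves only a countable subfield. So generic points $z_i\in p(Y_i)(k)$, for a field $k\supset F_0$, give a homomorphism
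\[
\rho:\Gal(\bar k/k)\to\overline\Gamma_{Y_1}\times\dots\times\overline\Gamma_{Y_r},
\]
defined up to conjugacy. By strong approximation, an open subgroup of the target is a quotient of a compact open subgroup $U$ of $\tilde H(\Af)$, where $\tilde H=\prod\tilde H_{Y_i}$.

\begin{lem}\label{comm}
Let $U_1,U_2\subset U$ be open subgroups and let $e\ge1$. The closed subgroup generated by the commutators $[U_1,U_2]$ is open. So is the closed subgroup generated by the $e$th powers in $U_1$.
\end{lem}

\begin{proof}
For almost all $\ell$, the group $\tilde H(\ZZ_\ell)$ lies in $U_1\cap U_2$, is perfect, and is generated by its pro-$\ell$ subgroups. At the other primes, use that the Lie algebra is semisimple.
\end{proof}

\section{Model theory}

\subsection{Axiomatisation}\label{axioms}

As in \cite{E}, we give $X^+$ a predicate for each special domain. Let $D$ be an elementarily equivalent structure, and write $D_Y$ for the interpretation of $Y$. Special maps, including the elements of $G^\ad(\QQ)^+$, induce maps between the sets $D_Y$. A \emph{cover} is a triple $\mathbf q=\langle D,F,q\rangle$, where $F\supset F_0$ is algebraically closed and $q:D\to S(F)$ satisfies
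\begin{enumerate}
\item[(SS)] $q(D_Y)=p(Y)(F)$ for every special domain $Y$;
\item[(SF)] $q(d)=q(d')$ if and only if $d'\in\Gamma d$.
\end{enumerate}
An isomorphism of covers is a pair $(\varphi,\sigma)$, where $\varphi$ preserves all $D_Y$, $\sigma$ is a field isomorphism over $F_0$, and $q'\varphi=\sigma q$.

Covers of infinite transcendence degree are the models of one $\mathcal L_{\omega_1,\omega}$-sentence. Under the hypothesis of Theorem \ref{model}(2), that sentence is therefore categorical in every infinite cardinality.

For $d\in D_Y$, put $q_\Phi(d)=(q(fd))_{f\in\Phi}$, and let $\hat q(d)\in\hat Z_Y(F)$ be the limit. By (SS), $q_\Phi$ maps $D_Y$ onto $Z_\Phi(F)$.

\subsection{Atoms}

By (S1), each $d\in D^n$ lies in $D_Y$ for a smallest $Y$. We then call $d$ generic in $D_Y$. An \emph{atom} is a generic point of some $D_Y$ with $Y$ simple. Two atoms are equivalent if a special isomorphism carries one to the other.

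If $q(d)\in p(Y')(F)$, then (SS) and (SF) give $d\in D_{\gamma Y'}$ for some $\gamma\in\Gamma^n$. It follows that $d\in D_Y$ is generic exactly when $q(d)$ is, and that two atoms are equivalent exactly when their images are. By (S4), a tuple of pairwise inequivalent atoms is generic in the product of their domains. By (S3), every element of $D$ is the image of such a tuple under a special map.

\begin{prop}\label{criterion}
Let $\mathbf q,\mathbf q'$ be covers and $\sigma:F\to F'$ an isomorphism over $F_0$. Let $d_i\in D_{Y_i}$ represent the classes of atoms of $\mathbf q$. Suppose that $d_i'\in D'_{Y_i}$ satisfy $\hat q'(d_i')=\sigma\hat q(d_i)$. Then there is an isomorphism $(\varphi,\sigma)$ with $\varphi(d_i)=d_i'$.
\end{prop}

\begin{proof}
The map $\sigma$ preserves genericity and equivalence, so the $d_i'$ represent the classes of atoms of $\mathbf q'$. Write each $e\in D$ as $f(\mathbf d)$, with $f$ special and $\mathbf d$ a tuple of distinct $d_i$. Put $\varphi(e)=f(\mathbf d')$.

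Any finitely many such expressions can be written with the same $\mathbf d$. As $\mathbf d$ is generic, $(f_1\mathbf d,\dots,f_n\mathbf d)$ lies in $D_Y$ if and only if $(f_1,\dots,f_n)$ maps the whole product domain into $Y$. The same is true of $\mathbf d'$. Hence $\varphi$ is a well-defined bijection preserving all predicates.

By Lemma \ref{levels}(2) and (SS), $q(f\mathbf d)$ is the unique point that completes the $q_{\Phi_i}(d_i)$ to a point of a certain special subvariety. The same description holds in $\mathbf q'$, so $q'\varphi=\sigma q$.
\end{proof}

\section{Categoricity}

In the next two conditions, the $Y_i$ are simple and $z_1,\dots,z_r$ are pairwise inequivalent generic points, $z_i\in p(Y_i)(k)$.

\begin{con}\label{C1}
If $k$ is finite over $F_0$, then $\rho$ has open image.
\end{con}

\begin{con}\label{C2}
Let $k$ be finitely generated over a compositum of algebraically closed fields $F_1,\dots,F_s$ of finite transcendence degree, $s\ge1$. If no $z_i$ is defined over any $F_j$, then $\rho$ has open image.
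\end{con}

\begin{teo}\label{suff}
Condition \ref{C2} implies the conclusion of Theorem \ref{model}(1). The two conditions together imply that covers of the same transcendence degree are isomorphic.
\end{teo}

Fix a transcendence basis $B$ of $F$. For finite $I\subset B$, let $F_I$ be the algebraic closure of $\QQ(I)$. For $I\neq\emptyset$, let $k_I$ be the compositum of $\QQ(I)$ and the $F_J$ with $J\subsetneq I$. Let $k^I$ be the compositum of $\QQ(I)$ and the $F_J$ with $J\not\supset I$. We first recall a standard fact about independent systems.

\begin{lem}\label{indep}
The fields $F_I$ and $k^I$ are linearly disjoint over $k_I$.
\end{lem}

\begin{proof}
As $F_I/k_I$ is Galois, it suffices to show $F_I\cap k^I=k_I$. Write an element $a$ of the intersection as a rational expression in $I$ and elements $c_j\in F_{J_j}$, with $J_j\not\supset I$. Choose a polynomial equation for each $c_j$ over $\QQ[J_j]$.

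Now specialise over $F_I$, sending the variables of $\bigcup J_j\setminus I$ to rational numbers. Since rational points are Zariski dense, we can keep the denominator and the leading coefficients non-zero. Then $a$ is fixed and $c_j$ is sent into $F_{J_j\cap I}$. Hence $a\in k_I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{suff}]
Identify $B$ with a transcendence basis of $F'$, and choose representatives for the classes of atoms of $\mathbf q$. The \emph{support} of an atom $d$ is the smallest $I$ with $q(d)$ defined over $F_I$. Well-order the finite subsets of $B$ compatibly with their size. At stage $I$ we define $\sigma:F_I\to F'_I$, together with the partners $d'$ of the representatives with support $I$.

Let $I\ne\emptyset$. By Lemma \ref{indep}, any extension of $\sigma|_{k_I}$ to $F_I$ is compatible with the earlier stages. Start with one such extension $\sigma_0$. Enumerate $F_I$ as $a_1,a_2,\dots$, and the representatives with support $I$ as $d_1,d_2,\dots$, with $d_n\in D_{Y_n}$.

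Suppose that $\sigma_{n-1}$ has been constructed. Let $V$ be the group of automorphisms of $F_I$ fixing
\[
k_I,\quad a_1,\dots,a_n,\quad \hat q(d_1),\dots,\hat q(d_{n-1}),\quad q(d_n).
\]
By Condition \ref{C2}, applied to $q(d_1),\dots,q(d_n)$, the image of $V$ in $\overline\Gamma_{Y_n}$ is open. So, for some level $\Phi$, the $V$-orbit of $\hat q(d_n)$ contains every point above $q_\Phi(d_n)$. Choose $d_n'\in D'_{Y_n}$ with $q'_\Phi(d_n')=\sigma_{n-1}q_\Phi(d_n)$. Then $\hat q'(d_n')=\sigma_{n-1}\tau\hat q(d_n)$ for some $\tau\in V$. Put $\sigma_n=\sigma_{n-1}\tau$.

The $\sigma_n$ converge pointwise to an embedding $F_I\to F_I'$. It is onto because $F_I'$ is algebraic over $\QQ(I)$.

At the initial stage $I=\emptyset$, we either use the given isomorphism of algebraic parts, or run the same argument over $F_0$ with Condition \ref{C1}. Proposition \ref{criterion} now gives an isomorphism. It extends the given one, because an algebraic point is the image of algebraic atoms under a special map.
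\end{proof}

\section{Arithmetic}

\subsection{Condition \ref{C2}}

\begin{prop}\label{geom}
Condition \ref{C2} holds for every Shimura variety.
\end{prop}

\begin{proof}
First let $s=1$, and embed the fields in $\CC$. Let $W$ be the locus of $z=(z_i)$ over $F_1$. By (S4), $W$ is Hodge-generic in $\prod p(Y_i)$, and its projection to each factor is non-constant. Pass to a neat level and to a smooth open part of $W$.

By Andr\'e's theorem \cite{An}, the connected algebraic monodromy group is normal in $\prod H_{Y_i}$, and a factor that it misses has constant period map. So the monodromy is Zariski dense. A Zariski dense subgroup of $\tilde H(\ZZ)$ has open closure in $\tilde H(\Af)$ \cite[Theorem 5.4]{Nr}. The Galois group of $F_1(z)$ surjects onto the geometric fundamental group, so its image is open. A finitely generated extension changes the image only by finite index.

For general $s$, write $k=k_0F_1\cdots F_s$. Here $k_0$ is finitely generated over $F_0$ and contains the coordinates of $z$ and a transcendence basis of each $F_j$. The groups $N_j=\Gal(\bar k/k_0F_j)$ are normal in $\Gal(\bar k/k_0)$, and each has open image. Their intersection $\Gal(\bar k/k)$ contains $[N_1,[N_2,\dots]]$, whose image is open by Lemma \ref{comm}.
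\end{proof}

\subsection{Condition \ref{C1}}

\begin{prop}\label{arith}
The hypothesis of Theorem \ref{model}(2) implies Condition \ref{C1}.
\end{prop}

\begin{proof}
Lift $z$ to a generic point $y$ of $Y=\prod Y_i$. Let $A$ be the product of the $A_x$ over the coordinates $x$ of $y$. Its Mumford--Tate group $M$ has adjoint group $H_Y$.

The Mumford--Tate conjecture is stable under products \cite{Co}, so it holds for $A$. By \cite[Theorem A]{CM}, the $\ell$-adic images are open in $M(\QQ_\ell)$ and almost all contain the commutator subgroup of $M(\ZZ_\ell)$. Over a suitable number field, the adelic image is their product \cite{Se2}. Consequently:
\begin{enumerate}
\item[$(*)$] the adelic image contains the image of an open subgroup of $\tilde H(\Af)$.
\end{enumerate}

Choose a Shimura datum with derived group $\tilde H$ covering that of $M$ \cite[\S3]{MS}. It gives canonical models for the tower of quotients of $Y$ by congruence subgroups of $\tilde H(\QQ)$. Special points are defined over abelian extensions of their reflex fields, and these fields have bounded degree. Hence all special points of this tower, of the tower for $M$, and of $S$ are defined over one field $\Omega\supset F_0$ that is abelian over a Galois extension of $\QQ$ of finite exponent. By Lemma \ref{comm}, $(*)$ persists over every finite extension of $\Omega$.

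Special points are Zariski dense. So the deck transformations of the tower, and its maps to the $\hat Z_{Y_i}$ and to the tower for $M$, are defined over $\Omega$. Over a finite extension of $\Omega$, both $\rho$ and the Tate module representation therefore factor through one representation $\tilde\rho$ with values in a compact open $U\subset\tilde H(\Af)$. By $(*)$, the image of $\tilde\rho$ contains an open subgroup up to central elements. Taking commutators and using Lemma \ref{comm}, we see that this image is open. So is that of $\rho$.
\end{proof}

This proves Theorem \ref{model}. Theorem \ref{main} follows from it and Theorem \ref{MT}, taking $D=X^+$ and $F=\CC$.

\subsection{Reduction of Theorem \ref{MT} to fourfolds}

By \cite{Co}, we may assume that $A$ is geometrically simple. The conjecture is known for elliptic curves, for CM abelian varieties, and in prime dimension \cite{Ta,Ch}. By \cite{MZ}, it holds for simple fourfolds unless the Mumford--Tate group is $\GSp_8$. That case is treated in Section \ref{four}.

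From now on, $p$ denotes a prime number, and we reuse letters freely. We always enlarge $K$ so that the Zariski closures of the Galois images are connected. We use three results of Serre and Bogomolov (see \cite{Se} and \cite[\S3]{Pi}):
\begin{itemize}
\item the Galois image is open in $G_\ell(\QQ_\ell)$;
\item the rank of $G_\ell$ is independent of $\ell$;
\item for primes $\fp$ in a set of natural density one, the Frobenius $\pi$ generates a Zariski dense subgroup of a maximal torus of $G_\ell$, for each $\ell\ne p$.
\end{itemize}

It remains here to treat sixfolds, where standard methods suffice.

\begin{lem}
The Mumford--Tate conjecture holds for simple sixfolds.
\end{lem}

\begin{proof}
The case $\End(A_{\bar K})=\ZZ$ is in \cite[Theorem 5.14]{Pi}. Exclude it and the CM case. Let $E$ be the centre of $\End(A_{\bar K})\otimes\QQ$, and let $K$ contain its Galois closure. By Faltings \cite{Fa}, the irreducible constituents $W_\sigma$ of $T_\ell\otimes\Qb_\ell$ are indexed by the embeddings of $E$, and remain pairwise non-isomorphic on open subgroups. By Albert's classification, one of the following holds:
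\begin{itemize}
\item $W_\sigma$ is symplectic of dimension $2$, $4$ or $6$;
\item $E=\QQ$ and $W_\sigma$ is orthogonal of dimension $6$;
\item $E$ is a CM field of degree $2$, $4$ or $6$, and $\dim W_\sigma$ is $6$, $3$ or $2$ respectively.
\end{itemize}

The connected centres of $G_\ell$ and the Mumford--Tate group agree \cite[Theorem 1.3.1]{Va}. So it suffices to show that $G_\ell^\der$ is the connected derived group of the centraliser of the endomorphisms in $\GSp_{12}$. The simple factors of $G_\ell^\der$ act by minuscule representations \cite[Corollary 5.11]{Pi}. By Goursat's lemma, failure therefore requires one of the following:
\begin{enumerate}
\item[(a)] $W_\sigma\cong W_\tau\otimes\chi$ for a character $\chi$ and some $\tau\ne\sigma$, where $\tau=\bar\sigma$ only if $E$ is imaginary quadratic;
\item[(b)] $E$ is imaginary quadratic and $G_\ell^\der$ acts on $W_\sigma$ as $\SL_2\otimes\SL_3$.
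\end{enumerate}

In case (a) we show that $\chi$ has finite order, contradicting Faltings. In the symplectic case $\chi^2=1$. So let $E$ be a CM field. For each embedding $K\to\Qb_\ell$, the Hodge--Tate weights of $W_\sigma$ and $W_\tau$ differ by a shift, so one set is constant exactly when the other is. Changing the embedding permutes the one, two or three infinite places of $E$ transitively. At some place the weights are non-constant, since $A$ is not CM. Hence they are non-constant at every place. As they lie in $\{0,1\}$, every shift is zero, and $\chi$ has finite order.

By ranks, if (b) occurs for one $\ell$ then it occurs for all. Choose $\fp$ of degree one with maximal Frobenius torus, and take $\ell=p$. The Hodge--Tate cocharacter has two weights on $W_\sigma$. It is therefore central on one of the two factors. The signature, which is $(3,3)$ or $\{2,4\}$, determines which. The adjoint representation of that factor is crystalline of weight zero, so its crystalline Frobenius has unit eigenvalues.

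The crystalline Frobenius and $\pi$ have the same eigenvalues on $W_\sigma$. Among the ratios of these eigenvalues, the roots of $\SL_2$ are those occurring three times, and the roots of $\SL_3$ are those occurring twice. Each of these two sets is thus stable under $\Gal(\Qb/\QQ)$. One of them consists of units at every place above $p$, and so has absolute value $1$ everywhere. Its elements are roots of unity, which contradicts the maximality of the torus.
\end{proof}

\section{Abelian fourfolds}\label{four}

\begin{teo}\label{fourfold}
If an abelian fourfold $A$ over a number field $K\subset\CC$ has Mumford--Tate group $\GSp_8$, then $G_\ell=\GSp_8$ for all $\ell$.
\end{teo}

We suppose otherwise and derive a contradiction. We may assume that $A$ is principally polarised. Implied constants may depend on $A$, $K$ and any fixed parameters.

\subsection{Tate modules}

By \cite{MZ} and the independence of the rank, every $G_\ell$ is geometrically the image of $\GL_2^3$ in the tensor product of the standard representations. Thus
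\[
G_\ell(\QQ_\ell)/\QQ_\ell^\times=B_\ell^\times/J_\ell^\times,
\]
where $J_\ell$ is a cubic \'etale $\QQ_\ell$-algebra and $B_\ell$ is a quaternion algebra over $J_\ell$.

By Wintenberger \cite{Wi} (see also \cite[Theorem 1.2]{Zy}), for large $\ell$ the closure of $G_\ell$ in $\GL(T_\ell)$ is reductive over $\ZZ_\ell$, and the Galois image contains the commutator subgroup of its $\ZZ_\ell$-points. Call $\ell$ \emph{split} if it is large and $J_\ell=\QQ_\ell^3$. After enlarging $K$, we have the following.
\begin{enumerate}
\item[(T1)] For each $\ell$ there is an $\cO_{J_\ell}$-order $R_\ell\subset B_\ell$ such that $R_\ell^\times$ fixes the homothety class of $T_\ell$, and the Galois group acts through $R_\ell^\times$ modulo scalars.
\item[(T2)] For split $\ell$, we have $T_\ell=M_1\otimes M_2\otimes M_3$ with each $M_i$ free of rank two, and $R_\ell=\prod\End(M_i)$. For any finite set of split primes, the Galois image in $\prod_\ell\PGL_2(\FF_\ell)^3$ contains $\prod_\ell\PSL_2(\FF_\ell)^3$.
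\end{enumerate}
Indeed, for large $\ell$ the adjoint group scheme is $\PGL_2$ over $\cO_{J_\ell}$, and we take $R_\ell$ maximal. For the finitely many other $\ell$, we take $R_\ell$ small and enlarge $K$. In (T2), the tensor product is irreducible modulo $\ell$, so its stable lattices are all homothetic. The last assertion follows from Goursat's lemma.

For split $\ell$, a line $m\subset M_1/\ell$ gives a Lagrangian subgroup $m\otimes M_2\otimes M_3$ of $A[\ell]$. Let $z$ be a tuple of distinct split primes. Choosing a line for each entry and dividing $A$ by the corresponding subgroups gives a point of $\cA_4(\bar K)$. Let $O_z$ be the set of these points. By (T2), it is a single Galois orbit, of size at most $\prod_{\ell\in z}(\ell+1)$.

\subsection{Congruences}

Let $\fp$ be a prime of degree one, of large norm $p$, with maximal Frobenius torus. Fix a place of $\bar K$ above it, and let $\bar A$ be the reduction.

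The eigenvalues of $\pi$ are square roots of the eight numbers $p\alpha_1^{\pm1}\alpha_2^{\pm1}\alpha_3^{\pm1}$, where the $\alpha_i^{\pm1}$ are the values of the roots. The $\alpha_i$ are multiplicatively independent. The $\alpha_i^{\pm1}$ are exactly the ratios of two eigenvalues that occur four times, so they form a Galois stable set. They have absolute value $1$, and each $p\alpha_i^{\pm1}$ is a product of two eigenvalues.

Put $u_i=\alpha_i+\alpha_i^{-1}$ and $s=u_1+u_2+u_3$. Then $ps\in\ZZ$ and $|s|\le6$. Also $s+3$ is the trace of $\pi$ on the Lie algebra of $G_\ell^\der$, and this trace is non-constant on $G_\ell$. By Chebotarev's theorem, the set $\cP$ of those $\fp$ with $s\notin\ZZ$ still has natural density one.

\begin{lem}\label{fields}
For $\fp\in\cP$, the reduction $\bar A$ is ordinary, and $L=\QQ(\alpha_1)$ is a sextic CM field with real subfield $J=\QQ(u_1)$. The Galois closure $\tilde J$ of $J$ does not depend on $\fp$.
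\end{lem}

\begin{proof}
Let $v$ be a valuation of $\Qb$ with $v(p)=1$. Then $v(s)=-1$, so $|v(\alpha_i)|\ge1$ for some $i$. Integrality of the eigenvalues gives $\sum|v(\alpha_i)|\le1$. Hence exactly one $\alpha_i$ is a non-unit at $v$, and $\bar A$ is ordinary.

No $\alpha_i$ is a root of unity, so each is a non-unit at some such $v$. These $v$ are all conjugate, and complex conjugation inverts $\alpha_i$. So the six numbers $\alpha_i^{\pm1}$ are conjugate.

For $\ell\ne p$, let $\phi_\ell\in R_\ell^\times$ represent Frobenius. Then $\alpha_1\mapsto\phi_\ell/\bar\phi_\ell$ identifies $L\otimes\QQ_\ell$ with $J_\ell[\phi_\ell]$, and $J\otimes\QQ_\ell$ with $J_\ell$. The primes that split completely in $J$ are thus independent of $\fp$, up to finitely many. They determine $\tilde J$.
\end{proof}

Enlarge $K$ to contain $\tilde J$. Then $p$ is split for every $\fp\in\cP$.

We need an analogue of $\phi_\ell$ at $p$. Take an inertia element with cyclotomic character $c\neq\pm1$. It acts semisimply on $T_p=M_1\otimes M_2\otimes M_3$, with eigenvalues $c$ and $1$. It must therefore be scalar on two of the factors, say $M_2$ and $M_3$. So the \'etale quotient of $T_p$ is isomorphic to $M_2\otimes M_3$, and $\pi$ acts on it as $\phi_2\otimes\phi_3$ with $\phi_i\in\GL(M_i)$.

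The $p$-divisible group of $\bar A$ over $\overline\FF_p$ is the sum of its \'etale part and the dual of that part. The corresponding lattice is
\[
T_p'=\ZZ_p^2\otimes M_2\otimes M_3,\qquad\pi=\phi_1\otimes\phi_2\otimes\phi_3,
\]
where $\phi_1={\rm diag}(1,p/\det(\phi_2\phi_3))$ and $\det(\phi_2\phi_3)$ means $\det\phi_2\det\phi_3$. An element of $\QQ[\pi]$ is an automorphism of the $p$-divisible group exactly when it is an automorphism of $T_p'$. As before, $L\otimes\QQ_p=\prod\QQ_p[\phi_i]$.

Let $\cO\subset L$ be the order with completions $\cO_{J_\ell}[\phi_\ell]$ for $\ell\ne p$, and $\prod\ZZ_p[\phi_i]$ at $p$. Locally, its discriminant over $\cO_J$ is generated by
\[
{\rm tr}(\phi)^2-4\det\phi=(u_1-2)\det\phi .
\]
The determinant is a unit except for $\phi_1$ at $p$, where it has valuation one. Hence the discriminant has norm
\begin{equation}\label{disc}
p\,|\Nm_{J/\QQ}(u_1-2)|\le64p.
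\end{equation}
Define the finite group
\[
C_\fp=L^\times\backslash\mathbb A_{L,f}^\times/\mathbb A_{J,f}^\times\hat\cO^\times,
\]
written additively.

Call $\ell$ \emph{adapted} to $\fp$ if it splits completely in $L$ and divides neither $p$ nor (\ref{disc}). A tuple is adapted if all its entries are. For large adapted $\ell$, Frobenius has exactly two eigenlines in $M_1/\ell$. They correspond to conjugate primes $\fl,\bar\fl$ of $L$ of norm $\ell$. Choose one of these and let $c(\ell)\in C_\fp$ be its class; the other has class $-c(\ell)$. If a point of $O_z$ is defined by eigenlines, its \emph{class} is the sum of the corresponding classes.

\begin{lem}\label{congr}
Let $z,z'$ be adapted to $\fp$. Points of $O_z$ and $O_{z'}$ that are defined by eigenlines and have the same class have isomorphic reductions, as polarised abelian varieties.
\end{lem}

\begin{proof}
Let $\mathbf T$ be the $\QQ$-torus generated by $\pi$ in $\QQ[\pi]^\times$. The $\alpha_i$ form a basis for the characters of $\mathbf T/\mathbb G_m$. So this quotient is the torus $L^\times/J^\times$, compatibly with the local identifications above.

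The finite ideles of $L$ thus act on the homothety classes of the lattices $T_\ell$ and $T_p'$. The group $\mathbb A_{J,f}^\times\hat\cO^\times$ fixes these classes. The lattices of our two points are obtained by applying the inverses of ideles representing the products of the primes attached to their eigenlines.

If the classes agree, an element of $L^\times/J^\times$ carries one family of lattices to the other, up to local scalars that are almost all units. By Hilbert's Theorem 90, this element lifts to $t\in\mathbf T(\QQ)$. After multiplying $t$ by a rational number, the lattices correspond exactly, so $t$ is an isomorphism between the reductions. It respects the polarisations up to a positive rational number. That number is $1$, since both are principal.
\end{proof}

\begin{lem}\label{class}
Let $h=|C_\fp|$. For $c\in C_\fp$, let $r(c)$ count the ideals of $L$ in the class $c$ that are prime to the conductor of $\cO$ and have norm at most $T$. If $p\le T^{4/3}$, then
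\[
\sum_c r(c)^2\ll_\varepsilon T^{2+\varepsilon}/h .
\]
\end{lem}

\begin{proof}
Write $\cO=\cO_J+\mathfrak f\cO_L$. By (\ref{disc}), $|d_L|\,\Nm_{J/\QQ}(\mathfrak f)^2\ll p$. The usual class number bound gives
\[
h\ll|d_L|^{1/2+\varepsilon}\Nm_{J/\QQ}(\mathfrak f)^{1+\varepsilon}\ll p^{1/2+\varepsilon}.
\]
The characters $\psi$ of $C_\fp$ are Hecke characters modulo $\mathfrak f\cO_L$, with analytic conductor $O(p)$.

Put $\Sigma(\psi)=\sum\psi(\mathfrak a)e^{-\Nm\,\mathfrak a/T}$. Then $\Sigma(1)\ll T^{1+\varepsilon}$. For $\psi\ne1$, use Mellin inversion on the line ${\rm Re}\,s=\varepsilon$ and the convexity bound \cite[Chapter 5]{IK}. This gives $\Sigma(\psi)\ll p^{1/2+\varepsilon}T^\varepsilon$. By Parseval's identity,
\[
\sum_c r(c)^2\ll h^{-1}\sum_\psi|\Sigma(\psi)|^2\ll T^{O(\varepsilon)}(T^2/h+p).
\]
Finally, $ph\ll p^{3/2+\varepsilon}\ll T^{2+O(\varepsilon)}$.
\end{proof}

\subsection{Adapted primes}

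We need many adapted pairs with $\ell$ and $p$ polynomially related. This is beyond the known effective Chebotarev theorems, so we average.

\begin{lem}\label{primes}
Fix $k^*\ge1$. Along some sequence $N\to\infty$, there are sets $\Lambda\subset[N,2N]$ of $N^{1-o(1)}$ split primes, and sets $\cP_k\subset\cP$ for $k\le k^*$, such that:
\begin{enumerate}
\item[(1)] the primes in $\cP_k$ have norm at most $N^{4k/3}$, and $|\cP_k|\ge N^{40k/31-o(1)}$;
\item[(2)] every element of $\Lambda^k$ is adapted to at least $N^{-o(1)}|\cP_k|$ primes of $\cP_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x\to\infty$, and let $\cP_k$ consist of the primes in $\cP$ of norm at most $x^{4k/3}$. Let $\mu$ be the probability measure proportional to $1/\Nm\,\lambda$ on the primes $\lambda$ of $\tilde J$ of degree one with $x\le\Nm\,\lambda\le x^{31/30}$. Then $\mu(\lambda)\asymp1/\Nm\,\lambda$.

For $I\subset\{1,2,3\}$, let $\chi_{\fp,I}$ be the primitive Hecke character of $\tilde J$ attached to the square root of $\prod_{i\in I}(u_i^2-4)$. Its conductor has norm $x^{O(1)}$. For each $\fp\in\cP_k$, and all but $O(1)$ primes $\lambda$ in the support of $\mu$,
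\begin{equation}\label{ind}
\frac18\sum_I\chi_{\fp,I}(\lambda)=
\begin{cases}1&\text{if }\Nm\,\lambda\text{ is adapted to }\fp,\\0&\text{otherwise.}\end{cases}
\end{equation}

\emph{Step 1. For $I\neq\emptyset$, the proportion of $\fp\in\cP_k$ with $\chi_{\fp,I}=\chi$ is $o(1)$, uniformly in $\chi$.}

Fix $R$ large split primes $\ell$. For each, consider the three components of Frobenius in $\PGL_2(\FF_\ell)$. If all three have exactly two eigenlines, then $\chi_{\fp,I}(\lambda)=1$ for every $\lambda\mid\ell$. If one has no eigenline and the others have exactly two, then $\chi_{\fp,I}(\lambda)=-1$ for some $\lambda\mid\ell$, because the $u_i$ are conjugate. So the equation $\chi_{\fp,I}=\chi$ excludes one of these two patterns at each $\ell$.

In each coset of $\PSL_2(\FF_\ell)^3$, both patterns have proportion at least $1/27$. There are only $2^R$ choices of excluded patterns. By (T2) and Chebotarev's theorem, the proportion in question is at most $(26/27)^R+o(1)$, uniformly in $\chi$. Now let $R$ grow.

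\emph{Step 2. For fixed $c,\eta>0$, only $O(1)$ primitive quadratic characters $\chi$ with conductor of norm at most $x^c$ satisfy $|\sum\mu(\lambda)\chi(\lambda)|\ge\eta$.}

Let $\chi_1,\dots,\chi_m$ be distinct such characters, and let $r$ be a large even integer. Let $\theta(\fn)=(\sum_{\mathfrak d\mid\fn}w_{\mathfrak d})^2$ be Selberg's sieve weight, with $|w_{\mathfrak d}|\le1$ and $w_{\mathfrak d}$ supported on $\Nm\,\mathfrak d<x$. It equals $1$ on ideals with no prime factor of norm below $x$. Summing over $x^r\le\Nm\,\fn\le x^{2r}$, we have
\[
\sum\frac{\theta(\fn)}{\Nm\,\fn}\ll_r1,\qquad
\sum\frac{\theta(\fn)\chi_i\chi_j(\fn)}{\Nm\,\fn}\ll\frac1x\quad(i\ne j).
\]
The first estimate is the sieve bound. For the second, expand $\theta$ and apply Landau's bound $\sum_{\Nm\,\fn\le y}\chi_i\chi_j(\fn)\ll x^{O(c)}y^{1-\delta}$, where $\delta>0$ depends only on $\tilde J$. Then take $r$ large in terms of $c$.

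The $r$-fold multiplicative convolution of $\mu$ satisfies $\mu^{*r}(\fn)\ll_r\theta(\fn)/\Nm\,\fn$. By Cauchy--Schwarz,
\[
m^2\eta^{2r}\le\Big(\sum_\fn\mu^{*r}(\fn)\sum_j\chi_j(\fn)\Big)^2
\le\sum_\fn\mu^{*r}(\fn)\Big(\sum_j\chi_j(\fn)\Big)^2\ll_r m+\frac{m^2}x.
\]
Hence $m=O(1)$.

\emph{Step 3. Dependent random choice.}

Fix $\kappa>0$ and an integer $t>(2k^*+1)/\kappa$. Choose $t$ primes from each $\cP_k$, independently and uniformly. Let $\Lambda_0$ be the set of $\ell\in[x,x^{31/30}]$ adapted to all of them. We regard $\mu$ as a measure on the $\ell=\Nm\,\lambda$.

Expand the product of the expressions (\ref{ind}). Consider a term in which some $I$ is non-empty, and condition on all the other chosen primes. By Step 1, the resulting character is one of the exceptions of Step 2 with probability $o(1)$. Since $\eta$ is arbitrary, the expectation of $\mu(\Lambda_0)$ is $8^{-tk^*}+o(1)$. Thus $\mu(\Lambda_0)\gg1$ with probability $\gg1$.

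A $k$-tuple adapted to fewer than $x^{-\kappa}|\cP_k|$ primes of $\cP_k$ lies in $\Lambda_0^k$ with probability at most $x^{-\kappa t}$. There are $O(x^{2k^*})$ tuples in all. So, for large $x$, some choice has $\mu(\Lambda_0)\gg1$ and contains no such tuple.

Some interval $[N,2N]$ with $x\le N\le x^{31/30}$ then contains $\gg N/\log N$ elements of $\Lambda_0$. Take these as $\Lambda$, and let $\kappa\to0$ slowly.
\end{proof}

\subsection{The auxiliary polynomial}

Embed $\cA_4$ in projective space over $\QQ$ by Siegel modular forms of a fixed weight. Since $\dim\cA_4=10$, we may assume that the first eleven coordinates are algebraically independent. For large $p$, the embedding extends to the coarse moduli scheme over $\ZZ_{(p)}$ \cite[V.2]{FC}. We may assume this for all $\fp\in\cP$. So isomorphic reductions give congruent points.

For $z\in\Lambda^k$, the points of $O_z$ have degree $O(N^k)$. They have logarithmic Weil height $O(\log N)$, by Faltings' isogeny estimate and his comparison of heights \cite[\S\S3--4]{Fa}. Call a subset of $\Lambda^k$ \emph{dense} if it consists of $N^{k-o(1)}$ tuples, each with distinct entries.

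\begin{prop}\label{aux}
Let $k^*\ge30$ be even, and take $\Lambda$ from Lemma \ref{primes}. There is a form $P$ of degree $O(N^6)$, not identically zero on $\cA_4$, that vanishes on $O_z$ for a dense set of $z\in\Lambda^{k^*}$.
\end{prop}

\begin{proof}
The sets $O_z$ with $z\in\Lambda^{30}$, together with their conjugates over $\QQ$, contain $O(N^{60})$ points. Choose $D\asymp N^6$ so that the number of monomials of degree $D$ in eleven variables is at least twice the number of points. Siegel's lemma, in the form of Bombieri and Vaaler \cite[\S2.9]{BG}, gives a non-zero integral form $P$ of degree $D$ in those variables that vanishes at all these points. Its coefficients have logarithmic size $O(D\log N)$.

Let $Z_k$ be the set of $z\in\Lambda^k$ with distinct entries such that $P$ vanishes on $O_z$. Then $Z_{30}$ is dense. We show that, for $30\le k\le k^*-2$, density of $Z_k$ implies density of $Z_{k+2}$.

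By Lemma \ref{primes}(2) and averaging, there are $N^{-o(1)}|\cP_k|$ primes $\fp\in\cP_k$ to each of which a dense subset of $Z_k$ is adapted. Fix such a $\fp$ and put $h=|C_\fp|$. Let $f(c)$ count the adapted $z\in Z_k$ for which $c(z):=\sum_{\ell\in z}c(\ell)$ equals $c$. Let $g(c)$ count the adapted $\ell\in\Lambda$ with $c(\ell)=c$. Then
\[
\sum f=N^{k-o(1)},\qquad\sum g=N^{1-o(1)},\qquad\sum f^2\le N^{2k+o(1)}/h.
\]
The last bound follows from Lemma \ref{class} with $T=(2N)^k$, since $f\le k!\,r$.

Let $f_0$ be the restriction of $f$ to the classes where $f\le2\sum f^2/\sum f$. Then $\sum f_0\ge\frac12\sum f$ and $\max f_0\le N^{k+o(1)}/h$. Summing over adapted $z\in Z_k$ and adapted $\ell,\ell'\in\Lambda$, we obtain
\[
\sum_{z,\ell,\ell'}f_0\big(c(z)+c(\ell)-c(\ell')\big)\ge\sum_c(f_0*g)(c)^2
\ge\frac{(\sum f_0)^2(\sum g)^2}h\ge\frac{N^{2k+2-o(1)}}h.
\]
So at least $N^{k+2-o(1)}$ terms on the left are non-zero. Only $O(N^{k+1})$ of the tuples $z'=(z,\ell,\ell')$ have a repeated entry. For each of the others, $O_{z'}$ has a point of class $c(z)+c(\ell)-c(\ell')$. By Lemma \ref{congr}, that point is congruent above $\fp$ to a zero of $P$.

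Now average over $\fp$. For a dense set of $z'\in\Lambda^{k+2}$, such a congruence occurs for at least $N^{40k/31-o(1)}$ primes $\fp$. Fix such a $z'$ and a point $y\in O_{z'}$. As $O_{z'}$ is a single Galois orbit, each of these $\fp$ lies under a place $w$ of $K(y)$ with
\[
|P(y)|_w<\max_i|y_i|_w^D .
\]
At all other finite places the weak inequality holds. If $P(y)\ne0$, the product formula bounds the number of places with strict inequality by
\[
O\big([K(y):\QQ]\,D\log N\big)=N^{k+8+o(1)}.
\]
But $40k/31>k+8$ for $k\ge30$. Hence $P(y)=0$, and $z'\in Z_{k+2}$.
\end{proof}

\subsection{A zero estimate}

Put $\mathcal G={\rm PGSp}_8(\QQ)^+$, and let $\Gamma$ be the image of ${\rm Sp}_8(\ZZ)$ in it. Hodge-generic points of the Siegel space $\HH_4$ have trivial stabiliser in $\mathcal G$.

We measure volumes with the invariant Chern form of the canonical bundle. At neat level, this bundle extends to an ample line bundle on the Baily--Borel compactification, and the volume of a subvariety is its degree (\cite{Mu}, \cite[\S5]{KY}). In particular, that volume is a positive integer. For subvarieties of $\cA_4$, volume is comparable to projective degree. The degree of a reducible variety means the sum of the degrees of all its components.

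\begin{lem}\label{stab}
Let $W\subsetneq\cA_4$ be an irreducible closed subvariety of positive dimension containing a Hodge-generic point. Let $\tilde W$ be an analytic component of its preimage in $\HH_4$, with stabiliser $\Theta\subset\mathcal G$. Then $[\Theta:\Theta\cap\Gamma]\ll\deg W$.
\end{lem}

\begin{proof}
By \cite{An}, $\Theta\cap\Gamma$ is Zariski dense. So the Lie algebra of the real closure of $\Theta$ is an ideal of $\mathfrak{sp}_8(\RR)$. It is proper because $\tilde W\ne\HH_4$. Hence $\Theta$ is discrete. It acts faithfully on $\tilde W$, so
\[
\vol(W)=[\Theta:\Theta\cap\Gamma]\,\vol(\Theta\backslash\tilde W).
\]
In particular, the index is finite, and $\Theta$ preserves a lattice in $\mathfrak{sp}_8(\QQ)$.

Let $\Gamma'\subset\mathcal G$ be the principal congruence subgroup of level $3$ for this lattice. It is neat, and $[\Theta:\Theta\cap\Gamma']\le|\GL_{36}(\FF_3)|$. The image of $\tilde W$ in $\Gamma'\backslash\HH_4$ is an algebraic subvariety, so it has volume at least $1$. Therefore $\vol(\Theta\backslash\tilde W)\ge|\GL_{36}(\FF_3)|^{-1}$.
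\end{proof}

In the next statement, $\Lambda\subset[N,2N]$ is any set of $N^{1-o(1)}$ primes. Let $A'$ be a Hodge-generic principally polarised complex fourfold, which may vary with $N$. Choose a Lagrangian subgroup of $A'[\ell]$ for each $\ell\in\Lambda$. For a tuple $z$ of distinct primes in $\Lambda$, let $y(z)\in\cA_4$ be the corresponding quotient. Since $\End(A')=\ZZ$, different sets of primes give different points.

\begin{prop}\label{zero}
For $0\le d\le9$ and $c>0$, there is a number $k(d,c)$ with the following property. If $k\ge k(d,c)$, then closed subvarieties $V\subset\cA_4$ of dimension at most $d$ and degree at most $N^c$ cannot contain $y(z)$ for a dense set of $z\in\Lambda^k$.
\end{prop}

\begin{proof}
For $d=0$, any $k>c$ will do. Let $d\ge1$, and fix an integer $k_1>3c$.

Let $\mathcal H\subset\cA_4\times\cA_4$ be the union of the Hecke correspondences given by integral similitudes with multiplier at most $(2N)^{2k_1}$. It is finite over each factor and has degree $N^{O(k_1)}$. Put $R=\mathcal H\cap(V\times V)$. Let $V'$ be the first projection of the union of the components of $R$ of dimension less than $d$. By B\'ezout's theorem, $\deg V'\le N^{c'}$, where $c'$ depends only on $c$ and $k_1$.

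Let $k_2\ge k(d-1,c')$. Suppose that $y(a,b)\in V$ for a dense set of $(a,b)\in\Lambda^{k_1}\times\Lambda^{k_2}$. By averaging, there are an $a_0$ and a dense set of $b$ such that $y(a_0,b)\in V$, and $y(a,b)\in V$ for a dense set of $a$. Apply the induction hypothesis to $V'$ with the base fourfold $y(a_0)$. We find such a $b$ with $y:=y(a_0,b)\notin V'$.

For a dense set of $a$, the point $(y,y(a,b))$ then lies on a $d$-dimensional component of $R$. Lift $y$ to $\tilde y\in\HH_4$. The preimage of $\mathcal H$ is a union of graphs of elements of $\mathcal G$. So for each such $a$ we obtain an element $g_a\in\mathcal G$ and a $d$-dimensional analytic component $\tilde W_a\ni\tilde y$ of the preimage of $V$. Moreover, $g_a\tilde W_a$ is another such component, and $g_a\tilde y$ lies over $y(a,b)$.

At most $\deg V$ such components pass through $\tilde y$, since the multiplicity of $V$ at $y$ is at most $\deg V$. The components also form at most $\deg V$ orbits under $\Gamma$. Hence, after multiplying the $g_a$ on the left by elements of $\Gamma$, there are $N^{k_1-2c-o(1)}$ distinct sets $a$ with the same $\tilde W_a$ and the same image $\tilde W=g_a\tilde W_a$.

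Fix one of them, $a_1$. The elements $g_ag_{a_1}^{-1}$ stabilise $\tilde W$. They send $g_{a_1}\tilde y$ to points with distinct images in $\cA_4$, so they lie in distinct cosets of $\Theta\cap\Gamma$. Lemma \ref{stab} gives $N^{k_1-2c-o(1)}\ll N^c$, which contradicts $k_1>3c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fourfold}]
Choose an even $k^*\ge\max(30,k(9,7))$, and take $P$ from Proposition \ref{aux}. For large $N$, its zero locus in $\cA_4$ has dimension at most $9$ and degree at most $N^7$. Choose one line in $M_1/\ell$ for each $\ell\in\Lambda$. The zero locus contains the resulting points $y(z)\in O_z$ for a dense set of $z\in\Lambda^{k^*}$. As $A$ is Hodge-generic, this contradicts Proposition \ref{zero}.
\end{proof}

This completes the proofs of Theorems \ref{MT} and \ref{main}.

\end{document}
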